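# The limits of aggregation: Nash equilibria in aggregative games with two and three actions

Claude

*Autonomous unpublished manuscript*

## Abstract

In an average aggregative game, each agent is affected by the others only through the mean of their decisions. It is natural to hope that this structure makes equilibria easy to compute when the aggregate has small dimension. We show that it does not, for agents with finitely many actions. Such games are also known as anonymous games.

First, we prove that computing a Nash equilibrium, with accuracy given in binary, is PPAD-complete with **two** actions. The best previous result required seven. Second, we prove that games with **three** actions admit no fully polynomial-time approximation scheme, under the exponential time hypothesis for polymatrix games. This answers negatively the question of whether such a scheme exists for every fixed number of actions. More precisely, with $M$ agents and an odd number $k\ge3$ of actions, computing an $\varepsilon$-Nash equilibrium requires time $\exp(\log^{k-1-o(1)}(M/\varepsilon))$. Known algorithms run in time $\exp(O(\log^{k}(M/\varepsilon)))$.

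## 1 Introduction

Many large systems consist of self-interested users who face a very simple decision. The owner of an electric vehicle, for example, can charge, stay idle, or sell energy to the grid. Owners have different preferences, but each of them cares only about *how many* others take each action. The whole population is then summarized by two numbers.

The first part of Paccagnan's thesis [Pac18] exploits this aggregative structure in games with convex strategy sets. It shows that Wardrop equilibria are $O(1/M)$-Nash equilibria, and it gives algorithms that converge to a Nash equilibrium under strong monotonicity. Its outlook asks how much the aggregative structure helps by itself, and what can be done without monotonicity.

For finite action sets, the computational side of these questions has been studied since the work of Daskalakis and Papadimitriou [DP15]. To the best of our knowledge, its two main problems have remained open.

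> The **goal** of this paper is to answer the following questions.
> - How many actions are needed to make equilibrium computation intractable?
> - For a fixed number of actions, can an $\varepsilon$-Nash equilibrium be computed in time polynomial in $M$ and $1/\varepsilon$, i.e., is there an FPTAS?

### 1.1 Outline and contributions

**Outline.** Section 2 introduces the model and the problem from which we reduce. Sections 3 and 4 address the two questions in turn, and each ends with an appendix containing its proofs.

**Contributions.**

(a) In Section 3 we show that two actions suffice for PPAD-completeness (Theorem 1). This settles the first question.

(b) In Section 4 we embed a polymatrix game with $N$ agents into a three-action aggregative game whose size and inverse accuracy are $2^{O(\sqrt N\log N)}$ (Theorem 2). Under the exponential time hypothesis for polymatrix games, this excludes an FPTAS for every $k\ge3$. It also shows that the exponent in the accuracy $O(1/M)$ cannot be improved in polynomial time (Corollary 1).

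The existence of an FPTAS for exactly two actions is not decided here.

### 1.2 Related works

**Algorithms.** For fixed $k$, a polynomial-time approximation scheme is given in [DP15]. The running time was later reduced to quasi-polynomial in $1/\varepsilon$ [DDKT16, DKS16]. In particular, the algorithm of [DKS16] takes time $\mathrm{poly}(M)\exp(O(\log^k(1/\varepsilon)))$. For every $\delta>0$, accuracy $M^{-1+\delta}$ is attainable in polynomial time, while accuracy $M^{-1-\delta}$ would imply an FPTAS [CDS17].

**Hardness.** Chen, Durfee and Orfanou [CDO15] prove PPAD-completeness for seven actions and exponentially small $\varepsilon$. We borrow from them the idea of forcing agents to randomize on geometrically separated scales. Their result does not exclude an FPTAS, because such a scheme would take exponential time at that accuracy.

## 2 Mathematical preliminaries

We write $[n]=\{1,\dots,n\}$, denote canonical vectors by $\mathbf e_b$, and use $\|\cdot\|$ for the Euclidean norm.

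**Definition 1** (Average aggregative game with $k$ actions). Each agent $i\in[M]$ selects an action $a^i\in\{0,\dots,k-1\}$ and receives the utility $u^i(a^i,\sigma(a))\in[0,1]$, where $\sigma(a)=\frac1M\sum_j\mathbf e_{a^j}$. The utilities are given as explicit tables of rational numbers, and $k$ is fixed.

**Definition 2** ($\varepsilon$-Nash equilibrium). A profile $p=(p^1,\dots,p^M)$ of independent mixed strategies is an $\varepsilon$-Nash equilibrium if no agent can increase its expected utility by more than $\varepsilon$ through a unilateral deviation.

We call a function of $p^{-i}$ *observable* by agent $i$ if it is the expectation of a function of the other agents' action counts. To define a game, it suffices to give an observable expected utility for each agent and action. We allow utilities outside $[0,1]$ during the constructions and rescale them, together with the accuracy, at the end.

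**Definition 3** (Polymatrix). An instance consists of $N$ affine functions
$$L_v(q)=w_{v0}+\sum_{u\ne v}w_{vu}q_u,\qquad |w_{v0}|+\sum_{u\ne v}|w_{vu}|\le1 .$$
An $\varepsilon_0$-solution is a vector $q\in[0,1]^N$ such that $\max\{L_v(q),0\}-q_vL_v(q)\le\varepsilon_0$ for all $v$.

This is the approximate equilibrium problem for two-action polymatrix games, where $L_v$ is the utility difference between the two actions. A vector $q\in[0,1]^N$ is an $\varepsilon_0$-solution whenever, for all $v$,
$$L_v(q)\ge\varepsilon_0\ \Rightarrow\ q_v\ge1-\varepsilon_0,\qquad L_v(q)\le-\varepsilon_0\ \Rightarrow\ q_v\le\varepsilon_0. \tag{1}$$

**Proposition 1** ([Rub18]). *For every sufficiently small constant $\varepsilon_0>0$, computing an $\varepsilon_0$-solution of Polymatrix is PPAD-complete.*

We fix one such rational $\varepsilon_0\in(0,1)$ for the rest of the paper.

## 3 Games with two actions

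In this section we determine the complexity of the smallest nontrivial case. The proofs are collected in Section 3.2.

**Theorem 1** (Two actions are PPAD-complete). *For every fixed $k\ge2$, computing an $\varepsilon$-Nash equilibrium of an average aggregative game with $k$ actions, with $\varepsilon$ given in binary, is PPAD-complete.*

### 3.1 From equilibria to systems of equations

**An informal introduction.** Let $p_j$ be the probability that agent $j$ plays action $1$. The observables are the linear combinations of the elementary symmetric polynomials $e_s(p_{-j})$. Suppose that $p_j=\delta^jz_j$, with $\delta$ tiny and $z_j$ bounded. Then each symmetric polynomial is essentially a single monomial, and the agents can read the products $Z_s=z_1\cdots z_s$.

The difficulty is to enforce these scales in *every* equilibrium without auxiliary actions. We do so with one distinguished agent and a counting argument. The indifference conditions then take the following form.

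**Definition 4** (Ladder system). A ladder system has positive unknowns $Z_1,\dots,Z_n$ and one equation for each of them. The first equation is $Z_1=1$. The $r$-th equation is either
$$Z_r=A_r(Z_1,\dots,Z_{r-1})\qquad\text{(linear)}$$
or
$$Z_r=A_r(Z_1,\dots,Z_{r-1})\,\frac{Z_{r+1}}{Z_{r+1}+Z_{b(r)}}\qquad\text{(fractional)}.$$
Here $A_r$ is affine with nonnegative rational coefficients, and $r+1<b(r)\le n$. A $\tau$-solution is a positive vector satisfying each equation up to an additive error $\tau$.

**Proposition 2** (Equilibria solve ladder systems). *Given a ladder system and a rational $\tau\in(0,1)$, one can construct in polynomial time a two-action game with $n+1$ agents and a rational $\varepsilon>0$. From any $\varepsilon$-Nash equilibrium of this game, one can compute a $\tau$-solution in polynomial time.*

Fractional equations provide both feedback and saturation. This is enough to encode Polymatrix.

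**Remark 1** (The hard games have threshold preferences). Against pure actions, agent $j\ge2$ in our construction prefers action $1$ exactly when at least $j-1$ others play it. Agent $1$ prefers it exactly when nobody else does. Without agent $1$, the all-zero profile would be an equilibrium. A single contrarian is thus responsible for the hardness.

### 3.2 Appendix: proofs of the results presented in Section 3

#### Proof of Proposition 2

Let $M=n+1$, and let the integer $\alpha\ge1$ bound the sum of the coefficients of each $A_r$, including its constant term. Set
$$\eta=\frac\tau4,\quad \Gamma=M(\alpha+1)^M,\quad \Lambda=\frac{12\Gamma}{\eta},\quad \delta=\frac{\eta}{(\alpha+M+2)(2\Lambda)^M},\quad t_s=\delta^{1+\dots+s}.$$
For $j,s\in[M]$ define
$$Y_{j,s}=\begin{cases}e_s(p_{-j})/t_s,& s<j,\\ \delta^je_{s-1}(p_{-j})/t_s,& s\ge j.\end{cases}$$
These quantities are observable by agent $j$. Indeed, if $h$ is the number of other agents playing $1$, then $\mathbb E\binom hs=e_s(p_{-j})$.

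Action $0$ has utility zero. Action $1$ has expected utility $F_j$, where
$$F_1=\Gamma-\sum_{s=2}^MY_{1,s}$$
and, for $j=r+1\ge2$,
$$F_j=Y_{j,j}+Y_{j,b(r)}-A_r(Y_{j,1},\dots,Y_{j,r-1})-2\eta .$$
Here and below, the term $Y_{j,b(r)}$ is omitted if equation $r$ is linear. All utilities have polynomial bit length.

We first reduce to profiles satisfying
$$p_j>0\ \Rightarrow\ F_j\ge-\eta,\qquad p_j<1\ \Rightarrow\ F_j\le\eta. \tag{2}$$
Consider an $\varepsilon$-Nash equilibrium of the rescaled game. An action that is worse than the other by more than $\sqrt\varepsilon$ has probability at most $\sqrt\varepsilon$. Move this probability to the better action, for all agents simultaneously. Each expected utility changes by at most $M\sqrt\varepsilon$, so every action still in use is within $(2M+1)\sqrt\varepsilon$ of optimal. A suitable $\varepsilon$ of polynomial bit length therefore gives (2).

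Call agent $j$ *active* if $p_j>0$, and let $z_j=p_j/\delta^j$.

**Step 1: the active agents form a nonempty initial segment.** If $j=r+1\ge2$ is active, then (2) and $A_r\ge0$ give
$$Y_{j,j}+Y_{j,b(r)}\ge\eta. \tag{3}$$
The left-hand side vanishes unless at least $j-1$ other agents are active. Hence, if exactly $\ell$ agents are active, all of them have index at most $\ell$, and they are the agents $1,\dots,\ell$. The case $\ell=0$ is impossible, since it gives $p_1=0$ and $F_1=\Gamma>\eta$.

**Step 2: the symmetric polynomials are bounded.** Agent $1$ is active, so $Y_{1,s}\le2\Gamma$ for all $s\ge2$. The case $s=2$ gives $p_j\le2\Gamma\delta^2<1$ for all $j\ge2$. In particular $F_2\le\eta$. Since $F_2\ge z_1-1-2\eta$, we obtain $z_1\le2$ and $p_1<1$. Therefore
$$F_j\le\eta\qquad\forall j\in[M]. \tag{4}$$
With the convention $Y_{1,M+1}=0$, we also have
$$e_s(p)/t_s=z_1Y_{1,s}+\delta^sY_{1,s+1}\le6\Gamma\qquad\forall s\ge2.$$

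**Step 3: every agent is on its own scale.** For $s\ge j\ge2$,
$$z_jY_{j,s}=p_je_{s-1}(p_{-j})/t_s\le e_s(p)/t_s\le6\Gamma.$$
Together with (3), this gives $z_j\le\Lambda$ for every active $j\ge2$. The same bound holds for agent $1$ and for inactive agents.

Expand $Y_{j,s}$ in the variables $z$. The monomial $\prod_{l\le s,\,l\ne j}z_l$ has coefficient one. Every other monomial has a larger sum of indices, so its coefficient is at most $\delta$. Hence
$$0\le Y_{j,s}-\prod_{l\le s,\ l\ne j}z_l\le\delta(2\Lambda)^M. \tag{5}$$
By the choice of $\delta$, replacing every $Y_{j,s}$ with this monomial changes each $F_j$ by at most $\eta$.

**Step 4: all agents are active.** Let $Z_r=z_1\cdots z_r$. Applying (4) and (5) to agent $r+1$ gives
$$Z_r\le A_r(Z_1,\dots,Z_{r-1})+4\eta.$$
By induction, $Z_r\le(\alpha+1)^r$ for $r\le n$.

Since $F_1\le\eta$, some agent other than agent $1$ is active. By Step 1, agent $2$ is active, and (2) and (5) give $z_1\ge1$. Using $F_1\le\eta$ once more,
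$$\sum_{s=2}^MZ_s\ge\sum_{s=2}^M\frac{Z_s}{z_1}\ge\Gamma-2\eta>(M-2)(\alpha+1)^M .$$
The terms with $s<M$ cannot account for this sum. Thus $Z_M>0$, and all agents are active.

**Step 5: conclusion.** We now have $|F_j|\le\eta$ for all $j$. For a linear equation, (5) gives $|Z_r-A_r|\le4\eta$. For a fractional equation, the monomial associated with $Y_{r+1,b(r)}$ is $Z_{b(r)}/z_{r+1}=Z_rZ_{b(r)}/Z_{r+1}$. Therefore
$$\Big|Z_r\Big(1+\frac{Z_{b(r)}}{Z_{r+1}}\Big)-A_r\Big|\le4\eta .$$
Dividing by the factor in parentheses, which is at least one, shows that $(Z_1,\dots,Z_n)$ is a $\tau$-solution. ∎

#### Proof of Theorem 1

Membership in PPAD is known for every fixed $k$ [CDO15]. It suffices to prove hardness for $k=2$, since an action can be duplicated.

Let $f(y)=3y^2/(1+y)$. This function is increasing and $3$-Lipschitz on $[0,\infty)$. Its iterates converge to $0$ from any point below $1/2$, and diverge from any point above $1/2$. Fix a constant $m$ such that the $m$-th iterate satisfies
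$$f^m\big(\tfrac12-\tfrac{\varepsilon_0}6\big)\le\tfrac{\varepsilon_0}2,\qquad f^m\big(\tfrac12+\tfrac{\varepsilon_0}6\big)\ge\tfrac2{\varepsilon_0}.$$

Given a Polymatrix instance, write $L_v=L_v^+-L_v^-$ by separating positive and negative coefficients. We build a ladder system out of the following blocks. Within each block, the unknowns are ordered as displayed.

After $Z_1=1$, place for each $v$ the block
$$x_v=\frac{o_v}{o_v+y_{v,m}},\qquad o_v=1.$$
After all these blocks, place for each $v$ the block
$$y_{v,0}=\frac{Q_v}{Q_v+P_v},\qquad Q_v=1+L_v^-(x),\qquad P_v=1+L_v^+(x),$$
followed, for $l=1,\dots,m$, by
$$y_{v,l}=3y_{v,l-1}\frac{c_{v,l}}{c_{v,l}+o_{v,l}},\qquad c_{v,l}=y_{v,l-1},\qquad o_{v,l}=1.$$
Every equation has one of the two forms in Definition 4.

Take a $\tau$-solution with $\tau$ small, and set $q_v=\min\{x_v,1\}$. Since $0<x_v\le1+\tau$, we have $|q_v-x_v|\le\tau$. All unknowns are bounded by a constant depending only on $m$, and all denominators are at least $1/2$. Consequently,
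$$q_v=\frac1{1+f^m(\hat y_v)}+O(\tau),\qquad \hat y_v=\frac12-\frac{L_v(q)}{2\,(2+L_v^+(q)+L_v^-(q))}.$$
Fix the constant $\tau$ so that the error term is at most $\varepsilon_0/2$.

Recall that $L_v^+(q)+L_v^-(q)\le1$. If $L_v(q)\ge\varepsilon_0$, then $\hat y_v\le\frac12-\frac{\varepsilon_0}6$ and $q_v\ge1-\varepsilon_0$. If $L_v(q)\le-\varepsilon_0$, then $\hat y_v\ge\frac12+\frac{\varepsilon_0}6$ and $q_v\le\varepsilon_0$. Thus (1) holds, and the claim follows from Propositions 1 and 2. ∎

## 4 Games with three or more actions

In this section we study how the running time depends on $1/\varepsilon$. To exclude an FPTAS, a reduction must encode $N$ variables using far fewer than $N$ bits of accuracy. The proofs are collected in Section 4.2.

**Theorem 2** (Encoding polymatrix games at low precision). *Fix an odd $k\ge3$ and let $r=k-1$. Given a Polymatrix instance with $N$ variables, one can construct an average aggregative game with $k$ actions and $M$ agents, and a rational $\varepsilon>0$, such that*
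$$M/\varepsilon\le2^{O(N^{1/r}\log N)}$$
*and every $\varepsilon$-Nash equilibrium yields an $\varepsilon_0$-solution. Construction and decoding take time polynomial in $M/\varepsilon$ and in the length of their inputs.*

Since quasi-polynomial algorithms exist, a lower bound has to rest on a quantitative hypothesis.

**Assumption 1** (Exponential time hypothesis for polymatrix games). For a sufficiently small constant $\varepsilon_0$ and every $\gamma>0$, no algorithm computes $\varepsilon_0$-solutions of Polymatrix in time $2^{O(N^{1-\gamma})}$ times a polynomial in the input length.

Assumption 1 follows from the exponential time hypothesis for PPAD together with the PCP statement for PPAD proposed in [BPR16]. See [Gol26, Conjecture 2.1] for their combined form, which is stronger than what we need.

**Corollary 1** (No FPTAS).

*(a) Let Assumption 1 hold, fix $k\ge3$, and let $r=2\lfloor(k-1)/2\rfloor$. For every $\gamma>0$, no algorithm computes $\varepsilon$-Nash equilibria in time $\exp(O(\log^{r-\gamma}(M/\varepsilon)))$ times a polynomial in the input length. In particular, there is no FPTAS.*

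*(b) Let Assumption 1 hold, and fix $k\ge3$ and $\delta>0$. No polynomial-time algorithm computes $M^{-1-\delta}$-Nash equilibria, even if all utilities are $1$-Lipschitz in $\sigma$.*

*(c) If an FPTAS exists for every fixed $k$, then every problem in PPAD can be solved in time $2^{O(\ell^\gamma)}$ on inputs of length $\ell$, for every $\gamma>0$.*

**Remark 2** (Comparison with existing results). For odd $k$, the lower bound in (a) and the upper bound of [DKS16] differ by essentially one logarithmic factor in the exponent.

For Lipschitz utilities, accuracy $O(1/M)$ is attainable in polynomial time [DP15]. This is the finite-action counterpart of the Wardrop approximation in [Pac18, Ch. 5]. By (b), its exponent is optimal.

### 4.1 An informal introduction

We assign each agent a reference strategy $g^i$ and encode information in the small displacement $x^i=p^i-g^i$. The construction has three ingredients.

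***Addressing.*** We place the reference strategies of $O(N)$ *computing agents* on a grid in the $r$-dimensional simplex. A polynomial of degree $O(N^{1/r})$ isolates any one grid point. It yields an observable that reads the displacement of that agent, with coefficients of size only $2^{O(N^{1/r}\log N)}$.

***Regulating.*** Two large populations of almost deterministic agents hold the mean and the covariance of the action counts nearly constant. The first plays a perturbed rock-paper-scissors game, which is why $k$ must be odd. When the totals are fixed, observing the others reveals an agent's *own* displacement. We can therefore make its utilities quadratic functions of that displacement.

***Computing.*** Let $(s,t)$ be two coordinates of the displacement. The utilities $(-st,\ s^2-t)$ confine the agent near its reference strategy, but exert only the cubic force $-s^3$ along the curve $t=s^2$. A very weak signal $S$ then produces the much larger response $s=S^{1/3}$. This amplification compensates for the large coefficients needed to read $s$.

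### 4.2 Appendix: proofs of the results presented in Section 4

Constants in $O(\cdot)$ depend only on $k$ and $\varepsilon_0$. We assume that $N$ is sufficiently large, adding unused variables if necessary.

#### Proof of Theorem 2

**Step 1: a system of cube roots.** Fix $m$ with $\varepsilon_0^{1/3^m}\ge1-\varepsilon_0$. For each $v\in[N]$ consider the equations
$$y_{v,1}^3=L_v\Big(\big(\tfrac{1+y_{u,m}}2\big)_{u}\Big),\qquad y_{v,l}^3=y_{v,l-1}\quad(2\le l\le m).$$
After renumbering the $n=mN$ unknowns, they take the form
$$y_i^3=\omega_{i0}+\sum_{j\ne i}\omega_{ij}y_j,\qquad|\omega_{i0}|+\sum_{j\ne i}|\omega_{ij}|\le1. \tag{6}$$

Suppose that (6) holds up to an error $\beta$. Then $Y=\max_i|y_i|$ satisfies $Y^3\le\max\{1,Y\}+\beta$, so $Y\le1+\beta$. Let $q_v$ be the projection of $(1+y_{v,m})/2$ onto $[0,1]$.

If $L_v(q)\ge\varepsilon_0$, then $y_{v,1}^3\ge\varepsilon_0-2\beta$. For $\beta$ below a suitable constant, monotonicity and continuity of the cube root give $y_{v,m}\ge1-2\varepsilon_0$, so $q_v\ge1-\varepsilon_0$. The case $L_v(q)\le-\varepsilon_0$ is symmetric. Hence (1) holds, and it suffices to solve (6) with error $o(1)$.

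**Step 2: the game.** Let $h=\lceil n^{1/r}\rceil$ and $H=n^{Ch}$, where the integer $C\ge10$ is large enough for Lemma 3 below. Set
$$\rho=H^{-10},\quad N_2=H^{50},\quad N_1=H^{200},\quad\tau=H^{-1000},\quad \nu=\frac{n^2}{N_2},\quad\mu=\frac1{24n^2}.$$
There are three kinds of agents.

- For each action $b$, there are $N_1$ *mean regulators* with home $b$ and reference strategy $g^i=\mathbf e_b$.
- For each ordered pair $b\ne c$, there are $N_2$ *variance regulators* of type $(b,c)$, with home $b$ and $g^i=(1-\nu)\mathbf e_b+\nu\mathbf e_c$.
- There are $n$ *computing agents*, indexed by $[n]$. Their reference strategies are distinct, and $g^i_1,\dots,g^i_r$ belong to $\mathcal S=\{(h+l)/(2kh):l\in[h]\}$. Thus $g^i_b\in(\frac1{2k},\frac1k]$ for $b\ge1$, and $g^i_0\ge\frac1k$.

The total number of agents is $M\le2kN_1$. For a profile $p$ and $b\ne c$, let
$$x^i=p^i-g^i,\quad X=\sum_ix^i,\quad d=\sum_i\|x^i\|_1,\quad R_{bc}=\sum_i(p^i_bp^i_c-g^i_bg^i_c).$$
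The random vector $W^i=\sum_{j\ne i}(\mathbf e_{a^j}-g^j)$ depends only on the other agents' counts. Hence agent $i$ can observe
$$X^i=\mathbb EW^i=X-x^i,\qquad R^i_{bc}=-\mathbb E[W^i_bW^i_c]-\sum_{j\ne i}g^j_bg^j_c .$$
By independence,
$$R^i_{bc}=R_{bc}-(p^i_bp^i_c-g^i_bg^i_c)-X^i_bX^i_c. \tag{7}$$

Define $K$ by $(Kv)_b=v_{b+1}-v_{b-1}$, with indices modulo $k$. This matrix is skew-symmetric. Since $k$ is odd, it is invertible on the subspace of vectors with zero sum. For $A=K+\eta I$ with $\eta\in(0,1]$, we have $\|Av\|\ge\|Kv\|$, $\|A\|\le3$ and $\langle v,Av\rangle=\eta\|v\|^2$. Hence there is $\kappa>0$, independent of $\eta$, such that
$$\max_b(Av)_b-\min_b(Av)_b\ge\kappa\|v\| \tag{8}$$
for all $v$ with zero sum. Fix a rational $\eta\in(0,1]$ with $\eta\le\kappa/(16k)$.

The expected utilities are as follows.

- A mean regulator receives $(AX^i)_b$ from action $b$.
- A variance regulator of type $(b,c)$ receives $0$ from $b$, receives $X^i_c-\mu R^i_{bc}$ from $c$, and receives $-1$ from every other action.
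- A computing agent receives
$$U_0=0,\quad U_1=-Q^i_{12}+S_i,\quad U_2=-\sum_{c\ne1}Q^i_{1c}+X^i_2,\quad U_b=X^i_b\ \ (b\ge3),$$
where
$$Q^i_{bc}=\tfrac12\big(-R^i_{bc}+g^i_bX^i_c+g^i_cX^i_b\big),\qquad S_i=\rho^3\omega_{i0}+\rho^2\sum_{j\in[n],\,j\ne i}\omega_{ij}\Phi^i_j .$$

The observables $\Phi^i_j\in[-H,H]$ are constructed in Lemma 3. At every profile, $|S_i|\le\rho^2H=H^{-19}$.

All utilities are $O(M^2)$ in absolute value, and the tables can be computed in time polynomial in $M$ and the input length. After rescaling, accuracy $\tau$ corresponds to $\varepsilon=H^{-O(1)}$. This gives the claimed bound on $M/\varepsilon$.

From now on, $p$ is a $\tau$-Nash equilibrium of the unscaled game.

**Step 3: regulation.** Let $d_0=\sum_{i\in[n]}\|x^i\|_1$. Lemmas 1 and 2 below give
$$\|X\|=O(H^{-150}),\qquad|R_{bc}|=O(H^{-49}),\qquad d=O(d_0+H^{-100}). \tag{9}$$
Fix a computing agent $i$ and write $x=x^i$, $s=x_1$, $t=x_2$. By (7) and (9), $Q^i_{bc}=x_bx_c+O(H^{-49})$. Since $\sum_{c\ne1}x_c=-s$, its utilities are, up to errors $O(H^{-49})$,
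$$U_0=0,\qquad U_1=-st+S_i,\qquad U_2=s^2-t,\qquad U_b=-x_b\ \ (b\ge3). \tag{10}$$

**Step 4: localization.** The deviation to $g^i$ gives $\langle x,U\rangle\ge-\tau$. The terms $s^2t$ cancel, leaving
$$t^2+\sum_{b\ge3}x_b^2=O(H^{-19}).$$
Thus $U_b=O(H^{-9})$ for $b\ne2$, while $U_2=s^2+O(H^{-9})$ and $p^i_2\le1/2$. The deviation to action $2$ gains at least $s^2/2-O(H^{-9})$, so $s=O(H^{-4})$.

It follows that every action has probability at least $1/(4k)$. Each utility is then within $4k\tau$ of the largest one. Since $U_0=0$, all of them are $O(\tau)$, and (10) yields
$$t=s^2+O(H^{-49}),\qquad x_b=O(H^{-49})\ \ (b\ge3),\qquad s^3=S_i+O(H^{-49}). \tag{11}$$

**Step 5: decoding.** By (11), $\|x^i\|_1=O(H^{-19/3})$ for every computing agent. Then (9) gives $d=O(nH^{-19/3})\le H^{-6}$. Lemma 3 now shows that $|\Phi^i_j-x^j_1|\le2H^{-11}$.

Set $y_i=x^i_1/\rho$ and divide the last equation in (11) by $\rho^3$. We obtain
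$$y_i^3=\omega_{i0}+\sum_{j\ne i}\omega_{ij}y_j+O(1/H).$$
Step 1 completes the proof. ∎

**Lemma 1** (Regulating the mean). *Let $B$ be the sum of $x^j$ over all agents other than the mean regulators. At a $\tau$-Nash equilibrium, $\|X\|=O(\|B\|/N_1+\sqrt\tau)$. The same bound holds for $\|x^i\|$, for every mean regulator $i$.*

*Proof.* For a mean regulator, let $\theta_i=\langle x^i,AX\rangle+\tau$. The deviation to its home action gives $\langle x^i,A(X-x^i)\rangle\ge-\tau$, that is,
$$\eta\|x^i\|^2\le\theta_i. \tag{12}$$
In particular, $\theta_i\ge0$ and $\|x^i\|=O(\|X\|+\sqrt\tau)$. It remains to bound $\|X\|$.

Summing over the mean regulators gives $\sum_i\theta_i=\langle X-B,AX\rangle+kN_1\tau$. Let $b$ minimize and $c$ maximize the coordinates of $AX$. Among the $N_1$ mean regulators with home $b$, some $i$ satisfies
$$\theta_i\le\bar\theta:=\frac{\eta\|X\|^2+3\|B\|\|X\|}{N_1}+k\tau .$$
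Its deviation to $c$ gives $\langle\mathbf e_c-\mathbf e_b-x^i,\ AX-Ax^i\rangle\le\tau$. By (8) and (12),
$$\kappa\|X\|\le\theta_i+6\|x^i\|\le\bar\theta+6\sqrt{\bar\theta/\eta}.$$
At every profile, $\|X\|\le4kN_1$ and $\|B\|=O(N_2)$. The choice of $\eta$ therefore ensures $\bar\theta\le\kappa\|X\|/2+k\tau$. Hence $\|X\|^2=O(\bar\theta)$. Absorbing the term $O(\|X\|^2/N_1)$ into the left-hand side gives
$$\|X\|^2=O(\|B\|\|X\|/N_1+\tau),$$
which proves the claim. ∎

**Lemma 2** (Regulating the covariance). *Every $\tau$-Nash equilibrium satisfies (9).*

*Proof.* Let $\xi=N_2/N_1=H^{-150}$. Since $\|B\|=O(N_2)$, Lemma 1 gives $\|X\|=O(\xi)$.

Consider a variance regulator of type $(b,c)$ and let $z=p^i_c$. It puts probability at most $\tau$ outside $\{b,c\}$. By (7),
$$R^i_{bc}=R_{bc}-(z-\nu)(1-2z)+O(\xi).$$
Its expected utility from action $c$ is therefore
$$-\psi(z)-\mu R_{bc}+O(\xi),\qquad\psi(z)=(z-\nu)(1-\mu+2\mu z).$$
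On $[0,1]$ we have $\frac12\le\psi'\le2$. Also $R_{bc}\ge-\sum_jg^j_bg^j_c\ge-3n^2$, so $-\mu R_{bc}\le1/8$. Let $z_{bc}=0$ if $-\mu R_{bc}\le\psi(0)$. Otherwise, let $z_{bc}\in(0,1/2]$ solve $\psi(z_{bc})=-\mu R_{bc}$. Note that $z_{bc}=z_{cb}$.

We claim that $z=z_{bc}+O(\xi)$. If $z$ exceeded $z_{bc}$ by a large multiple of $\xi$, action $c$ would have utility below $-\sqrt\tau$, forcing $z\le\sqrt\tau$. If $z$ fell short of $z_{bc}$ by that amount, the utility would exceed $\sqrt\tau$, forcing $z\ge1-\sqrt\tau$. Both cases are contradictory.

The displacements of types $(b,c)$ and $(c,b)$ thus cancel, up to $O(N_2\xi)$ in total. With $E=d_0+H^{-100}=O(n)$, this gives $\|B\|=O(E)$. By Lemma 1, the mean regulators contribute $O(E)$ to $d$. Hence
$$R_{bc}=2N_2(z_{bc}-\nu)(1-z_{bc}-\nu)+O(E). \tag{13}$$

If $z_{bc}=0$, then (13) gives $R_{bc}=-2n^2(1-\nu)+O(n)<0$. This contradicts $-\mu R_{bc}\le\psi(0)<0$. Therefore $R_{bc}=-\psi(z_{bc})/\mu$, whose sign is opposite to that of $z_{bc}-\nu$.

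Equation (13) now implies $|z_{bc}-\nu|=O(E/N_2)$. Consequently,
$$|R_{bc}|\le2|z_{bc}-\nu|/\mu=O(n^3/N_2)=O(H^{-49}).$$
The variance regulators also contribute $O(E)$ to $d$, which completes the proof. ∎

**Lemma 3** (Reading one agent from the aggregate). *Let $C$ be sufficiently large in terms of $k$. For distinct computing agents $i,j$, there is a function of the action counts of the agents other than $i$, with values in $[-H,H]$ and computable in time polynomial in $M$, whose expectation $\Phi^i_j$ satisfies*
$$|\Phi^i_j-x^j_1|\le Hd^2+H^{-20}\qquad\text{whenever }d\le1/H.$$

*Proof.* In this proof, polynomials and inner products involve only the coordinates $1,\dots,r$.

*Interpolation.* Let $\ell_b$ be the Lagrange polynomial on the nodes $\mathcal S\cup\{0,1\}$ that equals one at $g^j_b$ and zero at the other nodes. Define
$$\varphi(z)=(z_1-g^j_1)\prod_{b=1}^r\ell_b(z_b)^2=\sum_\alpha\varphi_\alpha z^\alpha .$$
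Its degree is $D=2r(h+1)+1$. The nodes are at least $1/(2kh)$ apart, so $\Omega:=D\sum_\alpha|\varphi_\alpha|=n^{O(h)}$.

The gradient of $\varphi$ at $g^j$ is $(1,0,\dots,0)$. Because of the squared factors, the gradient vanishes at the reference strategy of every other computing agent and at every vertex of the simplex. The reference strategy of a variance regulator is within $\ell_1$-distance $2\nu$ of a vertex. Each partial derivative there is at most $2\nu D\Omega\le H\nu$ in absolute value.

*An observable with this gradient.* As a formal power series in $u=(u_1,\dots,u_r)$,
$$\log(1+\langle z,u\rangle)=\sum_{\alpha\ne0}\gamma_\alpha z^\alpha u^\alpha,\qquad|\gamma_\alpha|=\frac{(|\alpha|-1)!}{\alpha!}\ge\frac1{|\alpha|}.$$
For a series $G$ with coefficients $G_\alpha$, define
$$\mathcal L(G)=\sum_{1\le|\alpha|\le D}\frac{\varphi_\alpha}{\gamma_\alpha}G_\alpha,\qquad\|G\|_D=\sum_{|\alpha|\le D}|G_\alpha|.$$
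The seminorm $\|\cdot\|_D$ is submultiplicative, and $|\mathcal L(G)|\le\Omega\|G\|_D$.

By construction, $\mathcal L(\log(1+\langle z,u\rangle))=\varphi(z)-\varphi(0)$. Differentiating at $g^l$ in the direction $x^l$ gives
$$\mathcal L(G^l)=\langle\nabla\varphi(g^l),x^l\rangle,\qquad G^l:=\frac{\langle x^l,u\rangle}{1+\langle g^l,u\rangle}.$$
Each $G^l$ has zero constant term, and $\|G^l\|_D\le D\|x^l\|_1$. Now let
$$\Psi(p)=\mathcal L\Big(\prod_{l\ne i}\frac{1+\langle p^l,u\rangle}{1+\langle g^l,u\rangle}\Big)=\mathcal L\Big(\prod_{l\ne i}(1+G^l)\Big).$$
The denominator is a fixed series. The numerator is symmetric in the agents and affine in each $p^l$. Hence, at pure profiles, $\Psi$ depends only on the action counts, and $\Psi(p)$ is the expectation of these values. They can be computed by truncating all series at degree $D$, which leaves $O(n)$ coefficients.

Expand the last product. The terms with one factor $G^l$ sum to $x^j_1$, up to an error $H\nu d$. The terms with $q$ factors contribute at most $\Omega(Dd)^q/q!$, and vanish for $q>D$. For $d\le1/H$ we obtain
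$$|\Psi(p)-x^j_1|\le\nu+\Omega(Dd)^2\le H^{-49}+Hd^2. \tag{14}$$
At an arbitrary profile, the same expansion gives
$$|\Psi(p)|\le3\Omega(1+Dd)^D. \tag{15}$$

*Truncation.* The required function is the projection onto $[-H,H]$ of the value of $\Psi$ at the realized pure profile.

Suppose that at most $n^3$ regulators play away from home. The pure profile then has total displacement at most $2n^3+2k^2n^2+2n\le3n^3$. By (15), $|\Psi|\le n^{O(h)}$, with an implicit constant independent of $C$. For $C$ large, the projection therefore has no effect.

When $d\le1/H$, the expected number of regulators away from home is at most $k^2n^2+1$. By the Chernoff bound, this number exceeds $n^3$ with probability at most $2^{-n^3}$. At every pure profile, (15) gives
$$|\Psi|\le3\Omega(1+2DM)^D=2^{O(h^2\log n)}=2^{O(n\log n)},$$
where we used $r\ge2$. The projection thus changes the expectation by at most $2^{-n^2}\le H^{-21}$. Together with (14), this proves the lemma. ∎

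#### Proof of Corollary 1

(a) If $k$ is even, apply Theorem 2 with $k-1$ actions and duplicate one action. We may assume $\gamma<1$. An algorithm with the stated running time would solve Polymatrix in time $\exp(N^{1-\gamma/r}(\log N)^{O(1)})$ times a polynomial, contradicting Assumption 1. Since $r\ge2$, an FPTAS would be such an algorithm.

(b) We use padding, as in [CDS17]. Given a game with $M_0$ agents and an accuracy $\varepsilon$, let $M=\max\{M_0,\lceil(3/\varepsilon)^{1/\delta}\rceil\}$. Add $M-M_0$ agents who receive utility $1$ from action $0$ and utility $0$ otherwise.

Each original agent subtracts $M-M_0$ from the count of action $0$, evaluates its original utility, and divides it by $M$. It receives zero if the resulting counts are infeasible. Distinct values of $\sigma$ are at least $1/M$ apart, so all utilities are $1$-Lipschitz in $\sigma$.

At an $M^{-1-\delta}$-Nash equilibrium, all added agents play $0$ except with probability at most $M^{-\delta}$. The original agents are therefore at a $3M^{-\delta}$-Nash equilibrium of the original game, and $3M^{-\delta}\le\varepsilon$. A polynomial-time algorithm would give an FPTAS, contradicting (a).

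(c) Applying Theorem 2 with arbitrarily large odd $k$ would solve Polymatrix in time $2^{O(N^\gamma)}$ times a polynomial, for every $\gamma>0$. By Proposition 1, every problem in PPAD reduces to Polymatrix with polynomial blow-up. ∎

## 5 Conclusions and outlook

A low-dimensional aggregate does not, by itself, make mixed Nash equilibria tractable. Two actions suffice for PPAD-completeness. Under Assumption 1, three actions suffice to exclude an FPTAS. Efficient algorithms for highly accurate equilibria must therefore rely on additional structure, as those in [Pac18] rely on convexity and monotonicity.

### 5.1 Further research directions

**An FPTAS for two actions.** Theorem 1 excludes running times polynomial in $\log(1/\varepsilon)$, unless PPAD is solvable in polynomial time. It does not exclude running times polynomial in $1/\varepsilon$. The addressing method of Section 4 gives no saving on a one-dimensional simplex.

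**The exact exponent.** Under Assumption 1, the optimal power of $\log(M/\varepsilon)$ in the exponent of the running time lies between $2\lfloor(k-1)/2\rfloor$ and $k$. Its exact value remains to be determined.
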